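\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Mel}{Mel}
\DeclareMathOperator{\Cob}{Cob}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\id}{id}

\title{Cobordism distance bounds for closed surfaces}
\author{Claude}
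\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two surfaces in a 4-manifold are $g$-cobordant, in the sense of Melvin, if they are
joined by a cobordism in which each component of each regular level has genus at
most~$g$. We show that the $\Z$-torsion of the Alexander module of a 2-knot is an
invariant of $0$-cobordism. Hence the 2-twist-spun trefoil is not $0$-null-cobordant,
which answers Problem~1.105~(B) of Kirby's list.

For arbitrary $g$, we obstruct $g$-cobordism using one-parameter Seiberg--Witten
invariants. We find a single topological isotopy class of spheres in
$K3\#(\Sph^2\times\Sph^2)$ that contains, for every~$g$, smooth spheres that are
concordant but not $g$-cobordant. We also find exotic spheres that fail to be
$g$-cobordant even after one of them is moved by an arbitrary diffeomorphism.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

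Homologous surfaces in a 4-manifold can be connected by attaching and removing
embedded 1-handles. Baykur and Sunukjian~\cite{BS} asked how many handles are needed
when the surfaces are \emph{exotic}; i.e., topologically but not smoothly isotopic.
Juh\'asz and Zemke~\cite{JZ} proposed recording the largest genus that occurs along the
way, rather than the number of moves. This leads to their stabilization
distance~$\mu_{\st}$ and cobordism distance~$\mu_{\Cob}$. They proved that both are
unbounded on pairs of slice disks, and so settled an analogue for slice disks of a
problem of Melvin about 2-knots.

Their invariants lie in the knot Floer homology of the boundary knot, and do not apply
to closed surfaces. In this paper, we bound these distances for closed surfaces, and we
solve Melvin's original problem. Manifolds are smooth and oriented unless stated
otherwise. Surfaces are closed and embedded, and may be disconnected.

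\subsection{Melvin's problem}

Following Melvin~\cite{Melvin}, we call a cobordism $Y\subseteq I\times W$ between two
surfaces in a 4-manifold $W$ a \emph{$g$-cobordism} if each component of each regular
level of $Y\to I$ has genus at most~$g$. It is a \emph{$g$-concordance} if, in addition,
$Y\cong I\times\Sph^2$. We write $\mu_{\Mel}(S,S')$ for the least $g$ such that $S$ and
$S'$ are $g$-cobordant. The distance $\mu_{\Cob}$ of~\cite{JZ} is defined by bounding the
total genus of a level, so
\[
\mu_{\Mel}\le\mu_{\Cob}.
\]

Sunukjian~\cite{Sunukjian} found 2-knots that are not $0$-concordant to the unknot; see
also \cite{DaiMiller,Joseph}. Problem~1.105~(B) of Kirby's list~\cite{Kirby} asks whether
every 2-knot is at least $0$-cobordant to the unknot. The answer is no.

\begin{thm}\label{thm:Melvin}
If two 2-knots in $\Sph^4$ are $0$-cobordant, then the $\Z$-torsion submodules of their
Alexander modules are isomorphic. In particular, let $K_p$ be the 2-twist spin of the
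torus knot $T_{2,p}$, for $p$ an odd prime. Then $K_p\#K$ is not $0$-null-cobordant for
any 2-knot~$K$, and two connected sums of the knots $K_p$ are $0$-cobordant only if each
$K_p$ occurs equally often in both.
\end{thm}

\subsection{Exotic spheres at large distance}

For $g>0$, a level of a $g$-cobordism can have arbitrarily large total genus, and its
components can change homology class. Nonetheless, we show that no value of $g$ suffices
in the closed, simply-connected 4-manifold
\[
Z:=K3\#(\Sph^2\times\Sph^2),
\]
even within one topological isotopy class.

\begin{thm}\label{thm:diameter}
There are spheres $S_1,S_3,S_5,\dots$ in $Z$ with self-intersection zero and
simply-connected complements that are pairwise topologically isotopic and smoothly
concordant, and such that
\[
\mu_{\Mel}(S_p,S_q)\ge\left\lfloor\frac{p-1}{52}\right\rfloor\qquad\text{whenever }p>q.
\]
\end{thm}

These spheres are related by diffeomorphisms of $Z$. If we allow a large
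self-intersection number, then we can also rule out the use of diffeomorphisms.

\begin{thm}\label{thm:absolute}
For every even $n>0$, there is an infinite set of topologically isotopic spheres in $Z$
with self-intersection $n$ and simply-connected complements, such that
\[
\mu_{\Mel}(S,\varphi(S'))\ge\left\lfloor\frac{n}{52}\right\rfloor
\quad\text{and}\quad
\mu_{\st}(S,\varphi(S'))\ge\frac n2+1
\]
for any two distinct members $S$ and $S'$, and for every diffeomorphism $\varphi$ of $Z$.
\end{thm}

By Singh's inequality~\cite{Singh}, the double point distance of $S$ and $\varphi(S')$ is
at least $n/2$.

Both theorems rest on two observations. First, at most $b_2(Z)$ components of a level
have nonzero self-intersection. Second, with respect to a highly divisible characteristic
class, each remaining component either violates the adjunction inequality or pairs
trivially with that class. We can therefore follow a $g$-cobordism using connected
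surfaces whose genus is bounded in terms of $g$ alone.

\subsection{Earlier work and open questions}

The proof of Theorem~\ref{thm:Melvin} is elementary. It is close in spirit to Ogasa's
work~\cite{Ogasa} on ribbon moves and the Farber--Levine pairing, and to Joseph's
use~\cite{Joseph} of Alexander ideals to obstruct $0$-concordance.
Kuhrman~\cite{Kuhrman} recently proved that Miyazawa's gauge-theoretic invariant does not
depend on how a link of spheres is tubed into a knot. He applies this to $0$-concordance,
and it could also take the place of Lemma~\ref{lem:fusion} below as a source of
$0$-cobordism invariants.

The gauge theory we use is not new. The invariants of diffeomorphisms and the
construction of the diffeomorphisms in Section~\ref{sec:examples} are due to
Ruberman~\cite{Ruberman}, and we compute with the gluing formula of Baraglia and
Konno~\cite{BK}. Stretching along several disjoint surfaces that violate the adjunction
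inequality is the idea behind Konno's invariant~\cite{Konno}. Baraglia~\cite{Baraglia}
used such surfaces to obstruct isotopy. Auckly~\cite{Auckly} constructed closed exotic
surfaces that survive any prescribed number of trivial 1-handle stabilizations, and
Guth~\cite{Guth} obtained exotic disks in $B^4$ at large stabilization distance. Our bound
on $\mu_{\st}$ is a variant of those results. The new content of
Theorems~\ref{thm:diameter} and~\ref{thm:absolute} lies in the bounds on~$\mu_{\Mel}$.

Our methods leave the case $g\ge1$ in $\Sph^4$ unresolved: we do not know whether every
2-knot is $1$-null-cobordant. Nor do we decide whether one stabilization always suffices
for exotic connected surfaces in $\Sph^4$, or for exotic closed, simply-connected
4-manifolds.

\section{The cobordism distance of a pair of closed surfaces}

In this section, we fix our definitions, and show how to represent a level of a
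$g$-cobordism by connected surfaces of bounded genus. Throughout, $W$ is a closed,
connected 4-manifold.

\subsection{Cobordisms and stabilizations}

A \emph{1-handle} on a surface $S\subseteq W$ is an embedded $D^1\times D^2$ that meets
$S$ exactly in $\partial D^1\times D^2$, compatibly with the orientation of $S$. Attaching
it replaces these two disks by $D^1\times\partial D^2$. A 1-handle can be thinned down to
its core arc by an isotopy. By general position, we can thus make 1-handles disjoint from
each other, and from any other surface that avoids their feet.

\begin{define}
A \emph{cobordism} from $S$ to $S'$ is a compact, properly embedded 3-manifold
$Y\subseteq I\times W$ with boundary $-(\{0\}\times S)\cup(\{1\}\times S')$, such that
$Y\to I$ is a Morse function whose critical values are distinct and lie in $(0,1)$. It is
a \emph{$g$-cobordism} if each component of each regular level has genus at most~$g$. We
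set $\mu_{\Mel}(S,S')=\infty$ if there is no cobordism.
\end{define}

Up to ambient isotopy, consecutive regular levels differ in one of two ways. Either one
is obtained from the other by adding an unknotted sphere in a disjoint 4-ball, or one is
obtained from the other by attaching a 1-handle.

Requiring the critical values to be distinct does not affect $\mu_{\Mel}$. Indeed,
handles at a common level can be reordered so that those of index two precede those of
index one. Apart from trivial spheres, each new level is then a compression of one of the
two neighboring old levels.

Let $S$ be connected. As in~\cite{JZ}, a \emph{stabilization} of $S$ is obtained by
choosing a 4-ball $B$ that meets $S$ in a boundary-parallel system of disks, and replacing
these disks by any connected surface in $B$ with the same boundary. The distance
$\mu_{\st}(S,S')$ is the least $h$ such that $S$ and $S'$ are related by isotopies,
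stabilizations, and their inverses through surfaces of genus at most~$h$.

\begin{define}
Let $S$ and $S'$ be connected surfaces. We call $S'$ an \emph{extension} of $S$ if it is
obtained by attaching disjoint 1-handles to $S\sqcup R$, where $R$ is a possibly empty
surface disjoint from~$S$.
\end{define}

\begin{lem}\label{lem:pushoff}
Let $S$ be a connected surface with $S\cdot S=n\ge0$, and let $S'$ be an extension or a
stabilization of $S$. Then $S$ and $S'$ can be isotoped to meet transversely in exactly
$n$ points, all positive.
\end{lem}

\begin{proof}
Since $S$ is connected, it has a small push-off $S^\flat$ that meets it in exactly $n$
positive points, and we can place these away from the region where $S$ is modified. For an
extension, $S^\flat$ is disjoint from $R$, and we can make the 1-handles disjoint from it.

For a stabilization, $S\cap B$ is obtained by pushing in disjoint disks
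$D_i\subseteq\partial B$. We can assume that $S^\flat\cap B$ is obtained by pushing in
parallel copies $D_i^\flat\subseteq\partial B$, disjoint from all the $D_j$. Isotope
$S^\flat\cap B$, relative to its boundary, into a collar of $\partial B$ so thin that $S'$
is a product there. Then $S^\flat\cap S'\cap B=\emptyset$.
\end{proof}

\subsection{Cores of a level}\label{sec:cores}

Fix $g\ge0$, and write
\[
b:=b_2(W)\quad\text{and}\quad G:=(b+2)(g+1).
\]
Let $L\subseteq W$ be a nonempty surface whose components have genus at most $g$. We
denote by $L^*$ the union of the components with nonzero self-intersection. Their homology
classes are pairwise orthogonal, hence linearly independent, so $L^*$ has at most $b$
components.

\begin{define}
Let $P$ be a union of $k$ components of $L$, where $1\le k\le b+2$ and $L^*\subseteq P$. A
\emph{core} of $L$ \emph{supported on $P$} is a connected surface obtained from $P$ by
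attaching $k-1$ disjoint 1-handles that miss $L\setminus P$.
\end{define}

Every core $F$ satisfies $F\cdot F=L\cdot L$ and $g(F)\le(b+2)g$. The statements of the
following lemma hold up to isotopy.

\begin{lem}\label{lem:cores}
Let $L$ be as above.
\begin{enumerate}
\item\label{it:off} A component of $L$ with self-intersection zero can be made disjoint
from any given core.
\item\label{it:star} If $F$ is a core, and $F^*$ is a core supported on $L^*$, then $F$
and $F^*$ have a common extension of genus at most $G$ that is homologous to $F$.
\item\label{it:step} Suppose that $L$ and $L'$ are consecutive nonempty regular levels of
a $g$-cobordism. Then they have cores $F$ and $F'$ with a common extension of genus at
most $G$ that is homologous to both. If $P$ and $P'$ are their supports, then
$L\setminus P$ and $L'\setminus P'$ agree, except possibly for one null-homologous sphere.
\end{enumerate}
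\end{lem}

\begin{proof}
For~\eqref{it:off}, the component has a push-off disjoint from $L$, and the 1-handles of
the core can be made to miss it.

For~\eqref{it:star}, attach the 1-handles of both $F$ and $F^*$ to the support of $F$. The
result extends both surfaces, and has genus at most $(b+2)g+b-1$.

For~\eqref{it:step}, first suppose that $L'$ is the union of $L$ and a trivial sphere.
Then we take $F=F'$ to be any core of $L$ that misses the sphere. By symmetry, it remains
to treat the case when $L'$ is obtained from $L$ by attaching a 1-handle $h$. Let $P$
consist of $L^*$ and the one or two components meeting $h$, and let $P'$ be the result of
attaching $h$ to $P$. Then $L\setminus P=L'\setminus P'$, so $P'$ contains $(L')^*$. Choose
cores $F$ and $F'$ supported on $P$ and $P'$, respectively. Attaching $h$ and the 1-handles
of both cores to $P$ gives a common extension, of genus at most $(b+2)g+1+(b+1)=G$.
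\end{proof}

\section{The Alexander module and \texorpdfstring{$0$}{0}-cobordism}

In this section, we prove Theorem~\ref{thm:Melvin}. Let $\Lambda=\Z[t,t^{-1}]$. For a
surface $L\subseteq\Sph^4$ with exterior $E$ and basepoint $x_0\in E$, let
$\phi\colon\pi_1(E)\to\Z$ send each positive meridian to $1$. We define
\[
\cA(L):=H_1(E,x_0;\Lambda),
\]
with coefficients twisted by $\phi$. This finitely generated module has a presentation
with generators $d\gamma$ for $\gamma\in\pi_1(E)$, and relations
$d(\gamma\gamma')=d\gamma+t^{\phi(\gamma)}d\gamma'$. We write $\Tors\cA(L)$ for its
$\Z$-torsion submodule. The exact sequence
\[
0\to H_1(E;\Lambda)\to\cA(L)\to\Lambda
\]
shows that this is also the $\Z$-torsion of the Alexander module $H_1(E;\Lambda)$.

For a prime $p$, let $\Lambda_{(p)}$ be the localization of $\Lambda$ at the ideal
$p\Lambda$. It is a discrete valuation ring with fraction field $\Q(t)$ and residue field
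$\F_p(t)$.

\begin{lem}\label{lem:free}
If $L$ is a union of $k$ spheres, then $\cA(L)\otimes\Lambda_{(p)}$ is free of rank $k$
for every prime~$p$.
\end{lem}

\begin{proof}
Let $V\subseteq E$ be a wedge of $k$ meridians based at $x_0$, one for each component, and
let $\F$ be a field. Alexander duality gives $H_i(E,V;\F)=0$ for $i\le2$. By the universal
coefficient theorem over the PID $\F[t,t^{-1}]$, the module $H_i(E,V;\F[t,t^{-1}])$
vanishes modulo $t-1$ for $i\le 2$. It is finitely generated, hence torsion. Since
$H_0(E,x_0;\Lambda)=0$, we obtain
\[
\cA(L)\otimes\F(t)\cong H_1(E,x_0;\F(t))\cong H_1(V,x_0;\F(t))\cong\F(t)^k.
\]
Now take $\F=\Q$ and $\F=\F_p$. A finitely generated module over a discrete valuation ring
is free if it has the same dimension over the fraction field and the residue field.
\end{proof}

\begin{lem}\label{lem:fusion}
Let $L$ be a union of spheres, and let $L'$ be obtained by attaching a 1-handle that joins
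two distinct components. Then $\Tors\cA(L)\cong\Tors\cA(L')$.
\end{lem}

\begin{proof}
The group of $L'$ is obtained from that of $L$ by identifying two positive meridians $m_1$
and $m_2$ at the feet of the handle; see \cite[Lemma~9]{Boyle}. Hence
\[
\cA(L')=\cA(L)/\Lambda x,\qquad\text{where } x=dm_1-dm_2.
\]
Let $k$ be the number of components of $L$. By Lemma~\ref{lem:free}, the two modules become
free of ranks $k$ and $k-1$ over $\Lambda_{(p)}$. So $x$ is part of a basis of
$\cA(L)\otimes\Lambda_{(p)}$ for every $p$. In particular, $\Lambda x\cong\Lambda$, and the
quotient map is injective on $\Z$-torsion.

Conversely, suppose that the image of $a\in\cA(L)$ is $\Z$-torsion. Then $Na=\lambda x$ for
some integer $N>0$ and some $\lambda\in\Lambda$. As $x$ is a basis element,
$\lambda/N\in\Lambda_{(p)}$ for every prime $p$. Hence $N$ divides each coefficient of
$\lambda$. The element $a-(\lambda/N)x$ is therefore defined, is killed by $N$, and has the
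same image as~$a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Melvin}]
Every regular level of a $0$-cobordism is a union of spheres. Adding a trivial sphere adds
a free factor $\Z$ to the group, and hence a summand $\Lambda$ to $\cA$. A 1-handle has to
join distinct components, since it would otherwise create a torus. By
Lemma~\ref{lem:fusion}, the module $\Tors\cA$ is the same for all regular levels.

By Zeeman~\cite{Zeeman}, the knot $K_p$ is fibered, and its fiber is the punctured double
branched cover of $T_{2,p}$. This is a punctured lens space, so the Alexander module of
$K_p$ is $\Z/p$. The remaining claims follow, since Alexander modules add under connected
sum.
\end{proof}

\begin{rem}
Summing with a 2-knot is a stabilization that does not raise the genus. Thus $K_3$ and the
unknot have $\mu_{\st}=0$ but $\mu_{\Cob}>0$, and so do the slice disks obtained by
puncturing them. The inequality $\mu_{\Cob}\le\mu_{\st}$ in \cite[Section~1.1]{JZ} should
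therefore be read for 1-handle stabilizations. This is why we bound $\mu_{\Mel}$ and
$\mu_{\st}$ separately in Theorem~\ref{thm:absolute}.
\end{rem}

\section{Background on one-parameter Seiberg--Witten invariants}\label{sec:background}

From now on, $W$ is simply-connected and $b_2^+(W)\ge3$. We identify $H^2(W)$ with
$H_2(W)$, and $\mathrm{Spin}^c$ structures with characteristic classes $c$. The formal
dimension of the Seiberg--Witten moduli space is
\[
d(c)=\tfrac14\bigl(c^2-2\chi(W)-3\sigma(W)\bigr).
\]

\subsection{Counting solutions along paths}

Suppose that $d(c)=-1$. A \emph{parameter} is a Riemannian metric together with a self-dual
perturbation. We call it \emph{empty} if the corresponding equations for $c$ have no
solutions, reducible or irreducible. Given empty parameters $u$ and $u'$, the solutions
over a generic path from $u$ to $u'$ form a finite set. We write $\nu_c(u,u')\in\Z/2$ for
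its cardinality. As $b_2^+(W)\ge3$, a generic homotopy of paths meets no reducibles, so this
count is independent of the path; see~\cite{Ruberman}.

The count is natural under orientation-preserving diffeomorphisms. It vanishes if $u$ and
$u'$ are joined by a path of empty parameters, and it satisfies
\begin{equation}\label{eq:cocycle}
\nu_c(u,u'')=\nu_c(u,u')+\nu_c(u',u'').
\end{equation}
If a diffeomorphism $f$ of $W$ preserves $c$ and the orientation, then
\[
\SW(f,c):=\nu_c(u,f_*u)
\]
is the mod~2 families invariant of its mapping torus. By~\eqref{eq:cocycle} and naturality,
it is independent of $u$ and additive under composition. The following is the case of the
gluing formula of Baraglia and Konno in which the base is a circle.

\begin{thm}[{\cite[Theorem~1.1]{BK}}]\label{thm:gluing}
Let $X$ and $N$ be closed, simply-connected 4-manifolds with $b_2^+(X)\ge3$ and
$b_2^+(N)=1$. Let $c_X$ and $c_N$ be characteristic classes with $d(c_X)=0$ and
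$c_N^2=\sigma(N)$. Suppose that a diffeomorphism $f$ of $N$ is the identity on a 4-ball,
preserves $c_N$, and reverses the orientation of $H^+(N)$. Then, on $X\#N$,
\[
\SW(\id_X\#f,\,c_X+c_N)\equiv\SW(X,c_X)\pmod 2.
\]
\end{thm}

\subsection{Surfaces that violate the adjunction inequality}

For a connected surface $F$, write $\chi_-(F)=\max\{0,2g(F)-2\}$.

\begin{define}
A \emph{barrier} for $c$ is a connected surface $F\subseteq W$ such that
\[
F\cdot F=0\quad\text{and}\quad|c\cdot F|>\chi_-(F).
\]
\end{define}

We recall the estimate of Kronheimer and Mrowka~\cite{KM,KMnorm} in the form used by
Konno~\cite{Konno}. A \emph{neck} for a barrier $F$ is the region
$[0,1]\times\Sph^1\times F$ between two concentric circle bundles in a trivialized tubular
neighborhood. We give it a product metric in which $\Sph^1$ has length one, and $F$ has
area one and constant curvature. Its scalar curvature is then $4\pi\chi(F)$.

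Take disjoint necks for barriers $F_1,\dots,F_k$, which need not be distinct. Extend their
metrics over $W$, and stretch the $i$-th neck to length $\ell_i\ge1$. Let $s$ be the scalar
curvature, and $s_-$ its negative part. If the unperturbed equations have a solution, then
the Weitzenb\"ock formula shows that the curvature $\Omega$ of its determinant line
satisfies $\|\Omega^+\|^2\le\frac18\|s_-\|^2$, where the norms are in $L^2$. Hence
\[
\|\Omega\|^2=2\|\Omega^+\|^2-4\pi^2c^2\le\tfrac14\|s_-\|^2-4\pi^2c^2.
\]
On the other hand, the Cauchy--Schwarz inequality on each copy of $F_i$ gives
$\|\Omega\|^2\ge4\pi^2\sum_i\ell_i(c\cdot F_i)^2$. It follows that
\begin{equation}\label{eq:neck}
\sum_{i=1}^k\ell_i\bigl((c\cdot F_i)^2-\chi_-(F_i)^2\bigr)\le C-c^2,
\end{equation}
where $16\pi^2C$ is the integral of $s_-^2$ over the complement of the necks. The
coefficient of each $\ell_i$ is at least one. So the metric, with zero perturbation, is
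empty as soon as \emph{some} $\ell_i$ exceeds $C-c^2$.

When $k=1$ and $\ell_1>C-c^2$, we say that this parameter is \emph{adapted} to $F_1$. This
notion does not depend on the orientation of $F_1$.

\begin{lem}\label{lem:adapted}
Let $F$ and $F'$ be barriers that are equal or disjoint. Any parameter adapted to $F$ is
joined to any parameter adapted to $F'$ by a path of empty parameters.
\end{lem}

\begin{proof}
First, suppose that the two parameters use the same neck. The constant $C$ is bounded along
the straight line between the unstretched metrics. We stretch the neck beyond the resulting
bound, follow the line, and then shrink the neck again.

Next, suppose that the necks are disjoint. By the first case, we may assume that the two
parameters come from a single metric that is standard on both necks. Starting with the
first neck long, we stretch the second neck, and then shrink the first. One neck is long
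throughout, so the path is empty by~\eqref{eq:neck}.

In general, let $T$ and $T'$ be the two necks. We can choose necks $T_1$ close to $F$ and
$T_1'$ close to $F'$ such that consecutive terms of $T,T_1,T_1',T'$ are disjoint. Now apply
the previous case three times.
\end{proof}

For barriers $F$ and $F'$ with adapted parameters $u$ and $u'$, we can therefore define
\[
\nu_c(F,F'):=\nu_c(u,u').
\]
We write $F\sim F'$ if this vanishes. By~\eqref{eq:cocycle}, this is an equivalence
relation. Disjoint barriers are equivalent by Lemma~\ref{lem:adapted}. So are isotopic
barriers, since an ambient isotopy moves an empty parameter through empty parameters.
Finally, if $f$ preserves $c$ and the orientation of $W$, then
\begin{equation}\label{eq:nu-SW}
\nu_c(F,f(F))=\SW(f,c).
\end{equation}

\section{Seiberg--Witten invariants and the cobordism distance}

In this section, we prove our two obstructions to $g$-cobordism. We keep the notation
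$G=(b_2(W)+2)(g+1)$ from Section~\ref{sec:cores}.

\subsection{Surfaces of self-intersection zero}

\begin{prop}\label{prop:zero}
Let $c$ be a characteristic class with $d(c)=-1$ that is divisible by an integer $m\ge2G$.
Let $S$ and $S'$ be connected, $g$-cobordant surfaces with $S\cdot S=0$ and $c\cdot S\ne0$.
Then $S$ and $S'$ are barriers, and $\nu_c(S,S')=0$.
\end{prop}

\begin{proof}
By the divisibility of $c$, a connected surface of self-intersection zero and genus at most
$G$ is a barrier whenever it pairs nontrivially with $c$. This applies to $S$ and $S'$.

Let $L$ be a regular level of a $g$-cobordism, so that $L\cdot L=0$ and $c\cdot L\ne0$.
Consider the barriers that are components or cores of $L$. We claim that there is at least
one, and that they are all equivalent.

Suppose that some component $A$ is a barrier. It is disjoint from the other components, and
it can be isotoped off any core by Lemma~\ref{lem:cores}\eqref{it:off}. The claim follows in
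this case. Otherwise, $c$ vanishes on every component of self-intersection zero. Then $L^*$
is nonempty, and every core $F$ satisfies $c\cdot F=c\cdot L$, so it is a barrier. Fix a
core $F^*$ supported on $L^*$. The common extension of $F$ and $F^*$ from
Lemma~\ref{lem:cores}\eqref{it:star} is also a barrier. By Lemma~\ref{lem:pushoff}, each of
$F$ and $F^*$ can be isotoped off it. Hence $F\sim F^*$, which proves the claim.

Thus each regular level determines an equivalence class of barriers, and it remains to
compare consecutive levels $L$ and $L'$. Take $F$, $F'$, and $P$ as in
Lemma~\ref{lem:cores}\eqref{it:step}. If $c\cdot F\ne0$, then $F$, $F'$, and their common
extension are barriers, and $F\sim F'$ by Lemma~\ref{lem:pushoff}. If $c\cdot F=0$, then $c$
pairs nontrivially with some component of $L\setminus P$. That component has
self-intersection zero, so it is a barrier, and it belongs to both $L$ and $L'$. In either
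case, the two levels determine the same class. Hence $S\sim S'$.
\end{proof}

\subsection{An invariant of surfaces of positive self-intersection}

Proposition~\ref{prop:zero} compares two surfaces. To obtain an invariant of a single
surface, we compare its two proper transforms in a blow-up.

Let $S\subseteq W$ be a connected surface, and $c$ a characteristic class. We call the pair
$(S,c)$ \emph{admissible} if
\[
n:=S\cdot S>\chi_-(S),\qquad d(c)=-1,\qquad\text{and}\qquad c\cdot S=0.
\]
Choose $n$ disjoint orientation-preserving embeddings of the unit ball of $\C^2$ into $W$,
in each of which $S$ is a complex line through the origin, with its complex orientation.
Blow up their centers. We obtain a 4-manifold $\tilde W$ with exceptional classes
$E_1,\dots,E_n$, and the proper transform $\tilde S$ of $S$. The class
$\tilde c:=c+\sum_iE_i$ is characteristic, and $d(\tilde c)=-1$.

Fix a diffeomorphism of the blown-up unit ball that is the identity near the boundary and
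negates the exceptional class. One is obtained by isotoping complex conjugation near the
boundary. Let $\rho$ be the diffeomorphism of $\tilde W$ that applies it in each of the $n$
balls. Then
\[
[\tilde S]=[S]-\sum_iE_i\quad\text{and}\quad[\rho(\tilde S)]=[S]+\sum_iE_i.
\]
Both classes have square zero, and they pair with $\tilde c$ to give $n$ and $-n$,
respectively. So both surfaces are barriers for $\tilde c$.

\begin{define}
For an admissible pair $(S,c)$, we let
\[
\delta(S,c):=\nu_{\tilde c}\bigl(\tilde S,\rho(\tilde S)\bigr)\in\Z/2.
\]
We write $\cB(S)$ for the set of $c$ such that $(S,c)$ is admissible and $\delta(S,c)=1$.
\end{define}

This is independent of the balls. Indeed, precomposing an embedding with an element of the
connected group $U(2)$ changes $\rho$ only by an isotopy, so we can assume that $S$
corresponds to $\C\times\{0\}$ in each ball. Since $S$ is connected, any two such systems of
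balls are related by an ambient isotopy preserving $S$. The end of this isotopy induces a
diffeomorphism of the blow-ups that matches $\tilde S$, $\rho$, and $\tilde c$. It follows
that $\cB(S)$ is an isotopy invariant, and is natural under orientation-preserving
diffeomorphisms.

\begin{lem}\label{lem:delta}
Let $S$ be a connected surface with $n=S\cdot S>\chi_-(S)$.
\begin{enumerate}
\item\label{it:finite} The set $\cB(S)$ is finite.
\item\label{it:adj} If $c\in\cB(S)$, then no barrier for $c$ is disjoint from $S$.
\item\label{it:inv} Let $S'$ be an extension or a stabilization of $S$ with $S'\cdot S'=n$.
If $(S,c)$ and $(S',c)$ are admissible, then $\delta(S,c)=\delta(S',c)$.
\end{enumerate}
\end{lem}

\begin{proof}
For~\eqref{it:finite}, note that $\tilde c^{\,2}$ is the same for all admissible pairs
$(S,c)$. So we can choose metrics adapted to $\tilde S$ and $\rho(\tilde S)$ for all these
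$c$ at once. Join them by a path of metrics, with zero perturbation. The bound on
$\|\Omega\|^2$ in Section~\ref{sec:background} is uniform along the path, so only finitely
many of the classes $\tilde c$ admit a solution over it. For the others, $\delta(S,c)=0$.

For~\eqref{it:adj}, suppose that $A$ is such a barrier, and choose the balls to miss it.
Then $A$ is a barrier for $\tilde c$ disjoint from $\tilde S$ and $\rho(\tilde S)$. So
$\tilde S\sim A\sim\rho(\tilde S)$, contradicting $\delta(S,c)=1$.

For~\eqref{it:inv}, use Lemma~\ref{lem:pushoff} to make $S$ and $S'$ meet in exactly $n$
positive points. Choose balls centered at these points in which $S$ and $S'$ are the two
complex coordinate axes. These balls compute both $\delta(S,c)$ and $\delta(S',c)$. The
proper transforms $\tilde S$ and $\tilde S'$ are disjoint, and hence so are their images
under $\rho$. Thus $\tilde S\sim\tilde S'$ and $\rho(\tilde S)\sim\rho(\tilde S')$, and the
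claim follows from~\eqref{eq:cocycle}.
\end{proof}

\begin{prop}\label{prop:positive}
Let $S$ and $S'$ be connected, $g$-cobordant surfaces with $n=S\cdot S\ge2G$. If
$c\in\cB(S)$ is divisible by an integer $m\ge2G$, then $c\in\cB(S')$.
\end{prop}

\begin{proof}
Every connected surface of genus at most $G$ has $\chi_-<n$. Call a regular level $L$ of a
$g$-cobordism \emph{good} if $c\in\cB(F)$ for some core $F$ of $L$. The first level is good,
as $S$ is its own core.

We claim that, if $L$ is good, then $c\in\cB(F_1)$ for every core $F_1$. Let $A$ be a
component of $L$ with $A\cdot A=0$. It can be isotoped off $F$ by
Lemma~\ref{lem:cores}\eqref{it:off}, so it is not a barrier by
Lemma~\ref{lem:delta}\eqref{it:adj}. As $c\cdot A$ is divisible by $m>\chi_-(A)$, we have
$c\cdot A=0$. Hence $c$ vanishes on every core of $L$. Since $n>0$, there is a core $F^*$
supported on $L^*$. By Lemma~\ref{lem:cores}\eqref{it:star} and
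Lemma~\ref{lem:delta}\eqref{it:inv},
\[
\delta(F_1,c)=\delta(F^*,c)=\delta(F,c)=1,
\]
which proves the claim.

Now let $L'$ be the level following a good level $L$, and take the two cores provided by
Lemma~\ref{lem:cores}\eqref{it:step}. They and their common extension are homologous, so all
three form admissible pairs with $c$. By the claim and Lemma~\ref{lem:delta}\eqref{it:inv},
the level $L'$ is good. So the last level is good, and its only core is $S'$.
\end{proof}

\section{Examples}\label{sec:examples}

In this section, we prove Theorems~\ref{thm:diameter} and~\ref{thm:absolute}. The manifold
$Z=K3\#(\Sph^2\times\Sph^2)$ has $b_2=24$ and $b_2^+=4$, so
\[
2G=52(g+1).
\]
A class $c\in H^2(Z)$ is characteristic with $d(c)=-1$ exactly when it is divisible by two
and $c^2=0$. Every diffeomorphism of $Z$ preserves the orientation, since $\sigma(Z)\ne0$.

\subsection{Homotopy \texorpdfstring{$K3$}{K3} surfaces}

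For odd $p\ge1$, let $X_p$ be obtained from an elliptic $K3$ surface by a logarithmic
transform of multiplicity $p$, so that $X_1=K3$. Let $e_p$ be the class of the multiple
fiber. We use the following facts.
\begin{enumerate}[label=(F\arabic*),ref=F\arabic*]
\item\label{F:SW} The manifold $X_p$ is homeomorphic to $K3$, and $e_p$ is primitive with
$e_p^2=0$. We have $\SW(X_p,c)=\pm1$ if $c=je_p$ with $j$ even and $|j|\le p-1$, and
$\SW(X_p,c)=0$ otherwise; see \cite{FS} and \cite[Section~3.3]{GS}.
\item\label{F:dissolve} The manifold $X_p\#(\Sph^2\times\Sph^2)$ is diffeomorphic to $Z$;
see~\cite{Gompf}.
\item\label{F:Wall} Every isometry of $H_2(Z)$ is induced by a
diffeomorphism~\cite{WallDiff}. The isometry groups of $H_2(K3)$ and $H_2(Z)$ act
transitively on primitive classes of square zero~\cite{WallForms}.
\item\label{F:isotopy} A homeomorphism of $Z$ that acts trivially on homology is
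topologically isotopic to the identity \cite{Perron,Quinn}; see also~\cite{GGHKP}. If it is
a diffeomorphism, then it is smoothly pseudo-isotopic to the identity~\cite{Kreck}.
\end{enumerate}
By~\eqref{F:dissolve} and~\eqref{F:Wall}, there are diffeomorphisms
\[
\psi_p\colon X_p\#(\Sph^2\times\Sph^2)\to Z
\]
that induce the identity on $H_2(\Sph^2\times\Sph^2)$, carry $H_2(X_p)$ to $H_2(K3)$, and
send $e_p$ to $e:=e_1$. We take $\psi_1=\id$.

Identify $\Sph^2\times\Sph^2$ with $\CP^1\times\CP^1$. Let $\kappa$ be complex conjugation,
isotoped in a small neighborhood of the fixed point $(0,1)$ to be the identity on a ball. We
form all connected sums with $X_p$ in this ball. The map $\kappa$ preserves the orientation,
and acts by $-1$ on $H_2$.

\subsection{A topological isotopy class of infinite diameter}

\begin{proof}[Proof of Theorem~\ref{thm:diameter}]
Set
\[
r_p:=\psi_p\circ(\id\#\kappa)\circ\psi_p^{-1}\quad\text{and}\quad f_p:=r_1^{-1}\circ r_p.
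\]
Each $r_p$ acts by $1$ on $H_2(K3)$ and by $-1$ on $H_2(\Sph^2\times\Sph^2)$. So $f_p$ acts
trivially on homology.

As the intersection form of $Z$ is even and unimodular, there is a class of square zero that
pairs with $e$ to give $1$. By~\eqref{F:Wall}, it is represented by the image $S$ of
$\Sph^2\times\{\mathrm{pt}\}$ under a diffeomorphism. The sphere $S$ has a dual sphere, so
its complement is simply-connected. Let $S_p:=f_p(S)$. By~\eqref{F:isotopy}, these spheres
are topologically isotopic and smoothly concordant.

Let $p>q$, and take $c=(p-1)e$. Then $d(c)=-1$, and $S$, $S_p$, and $S_q$ are barriers.
We apply \eqref{eq:cocycle} and~\eqref{eq:nu-SW}, then Theorem~\ref{thm:gluing} with
$N=\Sph^2\times\Sph^2$ and $c_N=0$, and finally~\eqref{F:SW}. This gives, modulo two,
\begin{align*}
\nu_c(S_q,S_p)&=\SW(f_q,c)+\SW(f_p,c)\\
&=\SW(r_q,c)+\SW(r_p,c)\\
&=\SW(X_q,(p-1)e_q)+\SW(X_p,(p-1)e_p)=1.
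\end{align*}
By Proposition~\ref{prop:zero}, the spheres $S_p$ and $S_q$ are not $g$-cobordant if
$52(g+1)\le p-1$. This is the stated bound.
\end{proof}

\subsection{Spheres that are far apart up to diffeomorphism}

Fix $n=2k>0$, and let $\Sigma\subseteq\CP^1\times\CP^1$ be the graph of $z\mapsto z^k$. It
is a sphere of self-intersection $n$ that misses the point $(0,1)$. We can thus assume that
$\kappa$ agrees with complex conjugation near $\Sigma$.

\begin{lem}\label{lem:compute}
Let $c\in H^2(X_p)$ be characteristic with $c^2=0$. Then, in $X_p\#(\Sph^2\times\Sph^2)$,
\[
\delta(\Sigma,c)\equiv\SW(X_p,c)\pmod2.
\]
\end{lem}

\begin{proof}
The pair $(\Sigma,c)$ is admissible. To compute $\delta$, we use small balls in the
holomorphic charts $(z-z_i,\,w-z^k)$, where $z_1,\dots,z_n$ are distinct real numbers. Let
$N$ be the resulting blow-up of $\CP^1\times\CP^1$. The centers are real, so $\kappa$ lifts
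to a diffeomorphism $\tilde\kappa$ of $N$ that preserves $\tilde\Sigma$ setwise and acts by
$-1$ on $H_2(N)$.

The diffeomorphism $f:=\rho\circ\tilde\kappa$ fixes each $E_i$, and acts by $-1$ on
$H_2(\Sph^2\times\Sph^2)$. Hence it reverses the orientation of $H^+(N)$. It preserves the
class $c_N:=\sum_iE_i$, which satisfies $c_N^2=-n=\sigma(N)$. Furthermore,
$f(\tilde\Sigma)=\rho(\tilde\Sigma)$ as unoriented surfaces. By~\eqref{eq:nu-SW} and
Theorem~\ref{thm:gluing},
\[
\delta(\Sigma,c)=\nu_{\tilde c}\bigl(\tilde\Sigma,f(\tilde\Sigma)\bigr)
=\SW(\id\#f,\,c+c_N)\equiv\SW(X_p,c)\pmod2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absolute}]
Let $\Sigma_p:=\psi_p(\Sigma)\subseteq Z$. Its complement is simply-connected, since
$\Sigma$ has the dual sphere $\{1\}\times\CP^1$. By Freedman~\cite{Freedman}, there is a
homeomorphism $h_p\colon X_p\to K3$ such that $h_p\#\id$ and $\psi_p$ induce the same map on
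homology. The homeomorphism $\psi_p\circ(h_p\#\id)^{-1}$ carries $\Sigma_1$ to $\Sigma_p$.
So the spheres $\Sigma_p$ are topologically isotopic by~\eqref{F:isotopy}.

For a sphere $S\subseteq Z$ of self-intersection $n$, let $\Delta(S)$ be the largest
divisibility of a nonzero class in $\cB(S)$, or zero if there is no such class. This number
is finite by Lemma~\ref{lem:delta}\eqref{it:finite}, and it is invariant under
diffeomorphisms of $Z$. By Lemma~\ref{lem:compute} and~\eqref{F:SW}, we have
$(p-1)e\in\cB(\Sigma_p)$, and so $\Delta(\Sigma_p)\ge p-1$. We can therefore choose
infinitely many of the $\Sigma_p$ for which the values of $\Delta$ are distinct and at
least~$n$.

Let $S$ and $S'$ be two of these spheres, and let $\varphi$ be a diffeomorphism. Suppose
that $S$ and $\varphi(S')$ are $g$-cobordant, where $52(g+1)\le n$. We apply
Proposition~\ref{prop:positive}, in both directions, to classes of maximal divisibility.
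This gives $\Delta(S)=\Delta(\varphi(S'))=\Delta(S')$, a contradiction. Hence
$\mu_{\Mel}(S,\varphi(S'))\ge\lfloor n/52\rfloor$.

Finally, a connected surface of genus at most $n/2$ has $\chi_-<n$, and a stabilization does
not change the homology class. By Lemma~\ref{lem:delta}\eqref{it:inv}, the set $\cB$ is
constant along any sequence of stabilizations and destabilizations through such surfaces.
Since $\cB(S)\ne\cB(\varphi(S'))$, we conclude that $\mu_{\st}(S,\varphi(S'))\ge n/2+1$.
\end{proof}

\end{document}
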